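\documentclass[10pt]{amsart}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\linext}[1]{\operatorname{LinExt}(#1)}
\newcommand{\LRmax}{\mathsf{LRmax}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ent}[2]{D(#1\,\|\,#2)}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Random-to-Random Shuffling for Poset Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

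\begin{document}

\begin{abstract}
A poset on $n$ elements cuts out a cone in the braid arrangement, whose chambers are its linear extensions. Ayyer, Schilling and Thi\'ery extended the random-to-random card shuffle to these chambers and made two conjectures about it. We prove both. For every poset,
\begin{itemize}
\item the second eigenvalue of the shuffle is at most $(1+\frac1n)(1-\frac2n)$, with equality exactly when the poset is disconnected, and
\item the shuffle mixes within $(1+o(1))\,n\log n$ steps.
\end{itemize}
Consequently, an almost uniform linear extension can be generated in time $O(n^2\log n)$. This improves the $O(n^3\log n)$ bound of Bubley and Dyer, and is optimal up to the logarithm when the poset is accessed through comparisons. We also estimate the distribution of the Whitney numbers of the cone in nearly quadratic time, and their sum in nearly cubic time. The mixing bound comes from an entropy inequality for billiards, which has a version for cones in every irreducible real reflection arrangement.
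\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The hyperplanes $x_p=x_q$ of the \emph{braid arrangement} cut $\R^n$ into $n!$ \emph{chambers}
$\K_\sigma=\{x_{\sigma_1}<\cdots<x_{\sigma_n}\}$, one for each permutation $\sigma=[\sigma_1,\ldots,\sigma_n]$. A poset $P$ on $[n]$ determines the \emph{cone} $\K_P$ on which $x_p<x_q$ whenever $p<_Pq$. The chambers inside $\K_P$ are indexed by the set $\linext{P}$ of \emph{linear extensions} of $P$, and we write $e(P)$ for their number. A theorem of Zaslavsky \cite{zaslavsky} splits $e(P)$ into the \emph{Whitney numbers} $c_k(P)$ of the cone. Dorpalen-Barry, Kim and Reiner \cite[Theorem 1.2]{DKR} found an explicit statistic $\LRmax_P$, extending the number of left-to-right maxima, for which
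\begin{equation}\label{eq:DKR}
\sum_{k\ge0}c_k(P)\,t^k=\sum_{\sigma\in\linext{P}}t^{\,n-\LRmax_P(\sigma)}.
\end{equation}
The Whitney numbers are thus determined by two things: the number of chambers in the cone, and the behavior of a random chamber.

Computing $e(P)$ exactly is $\#\mathsf{P}$-hard \cite{BW}, and the standard approach to both questions is to generate random chambers. Dyer, Frieze and Kannan \cite{DFK} showed that this can be done, approximately, in polynomial time. Karzanov and Khachiyan \cite{KK} analyzed the walk that crosses one wall at a time, and in 1999 Bubley and Dyer \cite{BD} brought its running time down to $O(n^3\log n)$. Wilson \cite{wilson} proved that this order is tight for adjacent transpositions, and Huber \cite{huber} attained it with an exact sampler. To our knowledge, $O(n^3\log n)$ has remained the best bound valid for all posets.

We study a walk that crosses many walls in one step. For $1\le k\le n-1$, the \emph{toggle} $\tau_k$ acts on the right of $\sigma\in\linext{P}$. It exchanges $\sigma_k$ and $\sigma_{k+1}$ if they are incomparable in $P$, and otherwise does nothing. Put
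\[
T_{ij}:=\begin{cases}\tau_i\tau_{i+1}\cdots\tau_{j-1}&\text{if }i\le j,\\ \tau_{i-1}\tau_{i-2}\cdots\tau_j&\text{if }i>j.\end{cases}
\]
The \emph{random-to-random shuffle} of Ayyer, Schilling and Thi\'ery \cite{AST} chooses $i,j\in[n]$ uniformly and independently, and replaces $\sigma$ by $\sigma T_{ij}$. Its transition matrix $M_P$ is symmetric, so the uniform distribution $U$ is stationary. When $P$ is not a chain, let $\lambda_2(P)$ be the second largest eigenvalue of $M_P$.

For example, let $P$ have the relations $1<_P3$, $2<_P3$ and $2<_P4$. The move $T_{14}$ acts on $1234$ by
\begin{equation}\label{eq:example}
\underline{1}234\ \overset{\tau_1}{\longmapsto}\ 2\underline{1}34\ \overset{\tau_2}{\longmapsto}\ 21\underline{3}4\ \overset{\tau_3}{\longmapsto}\ 214\underline{3}.
\end{equation}
The card $1$ travels to the right until it is blocked by $3$, and then $3$ travels on in its place.

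The model case is the antichain, for which the shuffle removes a random card from a deck and reinserts it at a random place. Here two facts are known:
\begin{align}
\lambda_2&=\left(1+\tfrac1n\right)\left(1-\tfrac2n\right),\label{eq:free-gap}\\
\text{mixing time}&=\left(\tfrac34+o(1)\right)n\log n.\label{eq:free-mix}
\end{align}
Equation \eqref{eq:free-gap} is part of the computation of the whole spectrum by Dieker and Saliola \cite{DS}; see also \cite{RSW}. In \eqref{eq:free-mix}, the lower bound is due to Subag \cite{subag} and the upper bound to Bernstein and Nestoridi \cite{BN}. The proofs in \cite{DS,BN} use representations of the symmetric group. These are not available for a general poset, whose toggles need not satisfy the braid relations. Nevertheless, Ayyer, Schilling and Thi\'ery conjectured that \eqref{eq:free-gap} is an upper bound for every poset, attained by the disconnected ones, and that the mixing time is always $O(n\log n)$. Our {\bf main results} prove these two conjectures.

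We now state the results in the order in which they are proved.
\vskip.1in

Section~\ref{sec:toggles} replaces the braid relation by an inequality, and uses it to control the action of the toggles on a filtration of the functions on $\linext{P}$. Section~\ref{sec:gap} deduces the following extension of \eqref{eq:free-gap}.

\begin{thm}\label{thm:gap}
For any poset $P$ on $[n]$ that is not a chain,
\[
\lambda_2(P)\le\left(1+\frac1n\right)\left(1-\frac2n\right),
\]
with equality if and only if $P$ is disconnected.
\end{thm}

By itself this gives mixing within $O(n^2\log n)$ steps. Section~\ref{sec:billiards} gains a further factor of $n$ by an independent argument, which views the moves $T_{ij}$ as billiard trajectories in the cone. Write $\Ent{\nu}{\mu}:=\int\log(d\nu/d\mu)\,d\nu$ for relative entropy.

\begin{thm}\label{thm:mix}
For any poset $P$ on $[n]$ with $n\ge2$, and any distribution $\pi$ on $\linext{P}$,
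\[
\Ent{\pi M_P}{U}\le\left(1-\frac1n\right)\Ent{\pi}{U}.
\]
Hence, from any starting point, the shuffle is within total variation distance $\eps$ of uniform after
$\lceil n\log(\eps^{-2}\,n\log n)\rceil$ steps.
\end{thm}

\noindent
By \eqref{eq:free-mix}, this number of steps is best possible up to a factor $\frac43+o(1)$. There is a similar statement (Theorem~\ref{thm:coxeter}) for cones in other reflection arrangements.

Section~\ref{sec:algorithms} turns to algorithms. A \emph{comparison} is a query, of unit cost, asking for the relation in $P$ between two given elements. Throughout, $0<\eps<1$.

\begin{coro}\label{cor:sample}
Let $P$ be a poset on $[n]$, accessed through comparisons.
\begin{itemize}
\item[(a)] A linear extension within total variation distance $\eps$ of uniform can be generated in time $O(n^2\log(n/\eps))$.
\item[(b)] Every algorithm doing this for $\eps=\frac14$ makes at least $\frac14\binom n2$ comparisons in the worst case.
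\item[(c)] With probability at least $\frac34$, all of the ratios $(c_0(P)+\cdots+c_k(P))/e(P)$ can be estimated simultaneously to within $\pm\eps$ in time $O(n^2\eps^{-2}\log(n/\eps))$.
\end{itemize}
\end{coro}

In the last result, arithmetic on real numbers, the functions $\exp$ and $\log$, and uniform random numbers in $[0,1]$ each count as one operation.

\begin{thm}\label{thm:count}
For any poset $P$ on $[n]$, one can estimate $e(P)$ to within a factor $\exp(\pm\eps)$, with probability at least $\frac34$, using $O(n^3\eps^{-2}\log^3(n/\eps))$ operations.
\end{thm}

\noindent
Up to logarithms, the counting algorithms of \cite{BD,BGHP} take $n^5$ operations in the worst case. General volume algorithms such as \cite{JLLV} make on the order of $n^3$ or more membership tests, each on a point of $\R^n$.

Several ideas in the proofs have been used elsewhere. Brown \cite{brown} studied a different family of random walks on the chambers of a cone. The toggles go back to Haiman and to Malvenuto and Reutenauer; see Stanley's survey \cite{stanley}. Lemma~\ref{lem:angle} is an angle condition of the kind used by Kassabov \cite{kassabov}, and a form of it for linear extensions appears in work of Leake, Lindberg and Oveis Gharan \cite{LLO} on adjacent transpositions. The recursion in Lemma~\ref{lem:C} is in the spirit of Oppenheim's trickle-down theorem \cite{oppenheim}. Toggles are treated as billiards in \cite{BDHKL}, and handing the motion from one particle to the next is the principle of event-chain Monte Carlo \cite{BKW}. Combining a transport map with a determinant inequality is a standard route to Brascamp--Lieb type inequalities, going back to Barthe \cite{barthe}. What we add is that the transport map is monotone along a whole billiard trajectory, collisions included.

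%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Toggles, a local inequality, and a filtration}\label{sec:toggles}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Preliminaries on toggles}
Fix a poset $P$ on $[n]$ with $n\ge2$. The toggles are involutions, and $\tau_k\tau_l=\tau_l\tau_k$ when $|k-l|\ge2$. They act transitively on $\linext{P}$, since a generic segment joining two chambers of $\K_P$ stays in $\K_P$ and crosses one hyperplane at a time.

Let $\HH$ be the space of real functions on $\linext{P}$, with its standard inner product. Setting $(\tau_kf)(\sigma):=f(\sigma\tau_k)$ makes each toggle a self-adjoint involution of $\HH$. A function fixed by all of the toggles is constant.

\begin{defn}
For $1\le j\le n$, let $\partial_j:=\tau_j\tau_{j+1}\cdots\tau_{n-1}$, so that $\partial_n=1$. Let $B:=\partial_1+\cdots+\partial_n$.
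\end{defn}

Since $T_{ij}=\partial_i\partial_j^{-1}$, we have $M_P=BB^*/n^2$. Both $B$ and $B^*$ preserve the constants and their orthogonal complement $\mathbf 1^\perp$. Therefore
\begin{equation}\label{eq:rayleigh}
\lambda_2(P)=\max_{0\ne h\in\mathbf 1^\perp}\frac{\|Bh\|^2}{n^2\|h\|^2}.
\end{equation}

\subsection{A substitute for the braid relation}

\begin{lem}\label{lem:angle}
Let $1\le k\le n-2$, let $y\in\HH$ be fixed by $\tau_k$, and put $w:=y-\tau_{k+1}y$. Then $\ip{w}{\tau_kw}\ge\frac12\|w\|^2$.
\end{lem}

\begin{proof}
Both sides are sums over the orbits of $\langle\tau_k,\tau_{k+1}\rangle$, so we may work within one orbit. It is the set of linear extensions of the three-element subposet $Q$ occupying positions $k,k+1,k+2$, and on it $y$ depends only on the last of these three letters.

If $Q$ has a greatest element, then $y$ is constant and $w=0$. If $Q$ has a least element, then $\tau_k$ acts trivially and the claim is clear. Otherwise $Q$ is an antichain, or a two-element chain together with an isolated element. The toggles then act as the generators of the symmetric group $\mathfrak S_3$ do, on orderings in the first case and on the position of the isolated element in the second. So the braid relation holds, and $\ip{y}{\tau_{k+1}\tau_k\tau_{k+1}y}=\ip{y}{\tau_k\tau_{k+1}\tau_ky}=\ip{y}{\tau_{k+1}y}$. Expanding gives $\ip{w}{\tau_kw}=\|y\|^2-\ip{y}{\tau_{k+1}y}=\frac12\|w\|^2$.
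\end{proof}

\subsection{The filtration}

\begin{defn}
For $0\le m\le n$, let $V_m\subseteq\HH$ be the subspace fixed by $\tau_1,\ldots,\tau_{m-1}$. Thus
\[
\HH=V_0=V_1\supseteq V_2\supseteq\cdots\supseteq V_n=\R\mathbf 1 .
\]
For $m\ge1$, let $W_m$ be the orthogonal complement of $V_m$ in $V_{m-1}$, and let $\Pi_m$ be the orthogonal projection onto $W_m$. Then $W_1=0$ and $\mathbf 1^\perp=W_2\oplus\cdots\oplus W_n$.
\end{defn}

The toggle $\tau_k$ fixes $V_m$ pointwise when $m>k$. It preserves $V_m$ when $m<k$, because it commutes with the toggles defining $V_m$. This gives the following.

\begin{prop}\label{prop:filtration}
Let $2\le m\le n$.
\begin{itemize}
\item[(a)] If $k\le m-2$, then $\tau_k$ fixes $W_m$ pointwise, so $\Pi_m\tau_k=\Pi_m$.
\item[(b)] If $k\ge m+1$, then $\tau_k$ preserves $W_m$, so $\Pi_m\tau_k=\tau_k\Pi_m$.
\item[(c)] The toggle $\tau_{m-1}$ preserves $W_{m-1}\oplus W_m$.
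\end{itemize}
\end{prop}

By (c), we can define a linear map $S_m\colon W_m\to W_{m-1}$ and a self-adjoint operator $C_m$ on $W_m$ by
\begin{equation}\label{eq:SC}
\tau_{m-1}y=S_my-C_my\qquad(y\in W_m).
\end{equation}
In particular, $S_2=0$ and $C_2=1$. Inequalities between self-adjoint operators will refer to their quadratic forms.

\begin{lem}\label{lem:C}
For $2\le m\le n$, the following hold.
\begin{itemize}
\item[(a)] $S_m^*S_m=1-C_m^2$.
\item[(b)] $S_m^*C_{m-1}S_m\le C_m(1+C_m)$ if $m\ge3$.
\item[(c)] $\frac1{m-1}\le C_m\le1$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) says that $\|\tau_{m-1}y\|=\|y\|$, and it implies $-1\le C_m\le1$.

For (b), take $y\in W_m$, which is fixed by $\tau_{m-2}$, and put $w:=y-\tau_{m-1}y=(1+C_m)y-S_my$. The first summand is fixed by $\tau_{m-2}$ and is orthogonal to the second. Hence
\[
\ip{w}{\tau_{m-2}w}=\|(1+C_m)y\|^2-\ip{S_my}{C_{m-1}S_my},
\qquad
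\tfrac12\|w\|^2=\ip{y}{(1+C_m)y}.
\]
Now Lemma~\ref{lem:angle} gives (b).

The lower bound in (c) holds for $m=2$. For $m\ge3$, let $c$ be an eigenvalue of $C_m$. Then $c\ne-1$, since otherwise an eigenvector would be fixed by $\tau_{m-1}$ and so lie in $V_m\cap W_m=0$. By induction, (a) and (b) give $(1-c^2)/(m-2)\le c(1+c)$. Dividing by $1+c$ yields $c\ge1/(m-1)$.
\end{proof}

\begin{ex}\label{ex:reflection}
The same definitions make sense when $\tau_k$ exchanges the standard basis vectors $\mathbf e_k,\mathbf e_{k+1}$ of $\R^n$. There $W_m$ is spanned by the unit vector
$u_m=(\mathbf e_1+\cdots+\mathbf e_{m-1}-(m-1)\mathbf e_m)/\sqrt{m(m-1)}$, and, with $u_1:=0$,
\begin{equation}\label{eq:young}
\tau_{m-1}u_m=\sqrt{1-\tfrac1{(m-1)^2}}\;u_{m-1}-\tfrac1{m-1}\,u_m,
\qquad
\tau_ku_m=u_m\quad\text{for }k\notin\{m-1,m\}.
\end{equation}
Since $\tau_k^2=1$, these relations determine the action on the span of $u_2,\ldots,u_n$, which is the reflection representation of $\mathfrak S_n$. Here the lower bound of Lemma~\ref{lem:C}(c) is attained.
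\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The second eigenvalue and proof of Theorem~\ref{thm:gap}}\label{sec:gap}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section proves the first theorem of the Introduction, which we repeat.

\vskip.1in
\noindent{\bf Theorem~\ref{thm:gap}.}
{\it For any poset $P$ on $[n]$ that is not a chain, $\lambda_2(P)\le(1+\frac1n)(1-\frac2n)$, with equality if and only if $P$ is disconnected.}
\vskip.1in

Fix $h\in\mathbf 1^\perp$, and let $h_j:=\partial_jh$. Thus $h_n=h$ and $h_j=\tau_jh_{j+1}$. All the $h_j$ have the same norm, so
\[
\mathcal E(h):=\sum_{i<j}\|h_i-h_j\|^2=n^2\|h\|^2-\|Bh\|^2 .
\]
Since $n^2-(n+1)(n-2)=n+2$, equation \eqref{eq:rayleigh} shows that the inequality to be proved is
\begin{equation}\label{eq:goal}
\mathcal E(h)\ge(n+2)\|h\|^2 .
\end{equation}
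One telescoping sum will supply the $n$, and a second will supply the $2$.

\subsection{Projecting the sequence $h_1,\ldots,h_n$}

For $2\le m\le n$, define vectors in $W_m$ by
\[
\alpha_m:=\Pi_mh_{m-1},\qquad \eta_m:=\Pi_mh_m,\qquad \beta_m:=\Pi_mh_{m+1}\quad(\text{the last for }m<n),
\]
and put $\eta_1=\beta_1=0$. By Proposition~\ref{prop:filtration}, we have $\Pi_mh_j=\alpha_m$ for all $j<m$, and $\|\Pi_mh_j\|=\|\beta_m\|$ for all $j>m$. Computing the norms of $h_1$ and $h_n$ therefore gives
\begin{equation}\label{eq:norms}
\|h\|^2=\sum_{m=2}^n\|\alpha_m\|^2=\|\eta_n\|^2+\sum_{m=2}^{n-1}\|\beta_m\|^2 .
\end{equation}
Because $\tau_{m-1}$ exchanges $h_{m-1}$ and $h_m$, Proposition~\ref{prop:filtration}(c) shows that it exchanges $\eta_{m-1}+\alpha_m$ and $\beta_{m-1}+\eta_m$. Taking components in $W_m$, we get
\begin{equation}\label{eq:recursion}
S_m^*\eta_{m-1}=\eta_m+C_m\alpha_m,\qquad S_m^*\beta_{m-1}=\alpha_m+C_m\eta_m .
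\end{equation}
We need some further notation:
\[
d_m:=\eta_m-\alpha_m,\qquad
\gamma_m:=\alpha_m+\tfrac1m d_m,\qquad
\Delta_m:=\tfrac{m-1}m-(1+C_m)^{-1},\qquad
r_m:=\ip{d_m}{\Delta_md_m}.
\]
The vector $\gamma_m$ is the average of $\Pi_mh_1,\ldots,\Pi_mh_m$. Lemma~\ref{lem:C}(c) gives $\Delta_m\ge0$, so $r_m\ge0$. Note that $\Delta_2=0$, and that $\gamma_2=0$ by \eqref{eq:recursion}.

\subsection{Two estimates}

\begin{lem}\label{lem:first}
We have
$\displaystyle\sum_{m=2}^n\frac{m-1}m\|d_m\|^2\ \ge\ \|h\|^2+\|\eta_n\|^2+\sum_{m=2}^nr_m$.
\end{lem}

\begin{proof}
Let $\Lambda_m:=\ip{\eta_m}{C_m^{-1}\eta_m}$ for $m\ge2$, and $\Lambda_1:=0$. Fix $m$, write $C=C_m$ and $S=S_m$, and put
\[
y:=\big(C(1+C)\big)^{-1}(\eta_m+C\alpha_m).
\]
For $m\ge3$, expanding $\|C_{m-1}^{1/2}(C_{m-1}^{-1}\eta_{m-1}-Sy)\|^2\ge0$ gives
\begin{equation}\label{eq:square}
\Lambda_{m-1}\ \ge\ 2\ip{\eta_{m-1}}{Sy}-\ip{Sy}{C_{m-1}Sy},
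\end{equation}
with equality only if $C_{m-1}^{-1}\eta_{m-1}=Sy$. By \eqref{eq:recursion} and Lemma~\ref{lem:C}(b), it follows that
\[
\Lambda_{m-1}\ \ge\ 2\ip{\eta_m+C\alpha_m}{y}-\ip{y}{C(1+C)y}=\ip{\eta_m+C\alpha_m}{y}.
\]
This also holds for $m=2$, where $y=0$. Now apply the scalar identity
\[
\frac{\eta^2}c-\frac{(\eta+c\alpha)^2}{c(1+c)}=\frac{(\eta-\alpha)^2}{1+c}-\alpha^2
\]
to each coordinate in an orthonormal eigenbasis of $C$. We obtain
\[
\Lambda_m-\Lambda_{m-1}\ \le\ \ip{d_m}{(1+C)^{-1}d_m}-\|\alpha_m\|^2=\tfrac{m-1}m\|d_m\|^2-r_m-\|\alpha_m\|^2 .
\]
Sum over $m$, and use \eqref{eq:norms} together with $\Lambda_n\ge\|\eta_n\|^2$.
\end{proof}

\begin{lem}\label{lem:second}
For $3\le m\le n$, we have $\|\gamma_m\|^2\le\frac{m-2}m\left(\|\beta_{m-1}\|^2+\frac12r_m\right)$.
\end{lem}

\begin{proof}
Drop the subscript $m$. By \eqref{eq:recursion},
\[
(1+C)^{-1}S^*\beta_{m-1}=\alpha+d-(1+C)^{-1}d=\gamma+\Delta d .
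\]
Pairing this with $\gamma$ shows that $\|\gamma\|^2$ is the inner product of the two vectors
\begin{equation}\label{eq:CS}
\Big(\beta_{m-1},\ -\tfrac1{\sqrt2}\Delta^{1/2}d\Big)
\qquad\text{and}\qquad
\Big(S(1+C)^{-1}\gamma,\ \sqrt2\,\Delta^{1/2}\gamma\Big)
\end{equation}
in $W_{m-1}\oplus W_m$. The first has squared norm $\|\beta_{m-1}\|^2+\frac12r_m$. By Lemma~\ref{lem:C}(a), the second has squared norm
\[
\big\langle\gamma,\ \big((1-C)(1+C)^{-1}+2\Delta\big)\gamma\big\rangle=\tfrac{m-2}m\|\gamma\|^2 .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:gap}]
We have $\mathcal E(h)=\sum_{m=2}^n\mathcal E_m$, where $\mathcal E_m:=\sum_{i<j}\|\Pi_mh_i-\Pi_mh_j\|^2$. The pairs $i<j\le m$ contribute $(m-1)\|d_m\|^2$ to $\mathcal E_m$. For each $j>m$, the pairs with $i\le m$ contribute $\frac{m-1}m\|d_m\|^2+m\|\Pi_mh_j-\gamma_m\|^2$. Hence
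\begin{equation}\label{eq:Em}
\mathcal E_m=n\,\frac{m-1}m\|d_m\|^2+\sum_{j>m}m\,\|\Pi_mh_j-\gamma_m\|^2+\sum_{m<i<j}\|\Pi_mh_i-\Pi_mh_j\|^2 .
\end{equation}
For $m\ge3$ and any vector $b$, there is the identity
\begin{equation}\label{eq:hardy}
m\|b-\gamma_m\|^2=2\|b\|^2-\frac{2m}{m-2}\|\gamma_m\|^2+(m-2)\Big\|b-\frac m{m-2}\gamma_m\Big\|^2 .
\end{equation}
Take $b=\Pi_mh_j$ and apply Lemma~\ref{lem:second}. This shows that the middle term of \eqref{eq:Em} is at least
\[
(n-m)\left(2\|\beta_m\|^2-2\|\beta_{m-1}\|^2-r_m\right)
\]
for $3\le m\le n-1$. The same bound holds for $m=2<n$, since $\gamma_2$, $\beta_1$ and $r_2$ vanish. Summing by parts, the middle terms add up to at least
\[
2\sum_{m=2}^{n-1}\|\beta_m\|^2-\sum_{m=2}^n(n-m)r_m=2\|h\|^2-2\|\eta_n\|^2-\sum_{m=2}^n(n-m)r_m .
\]
Adding $n$ times the inequality of Lemma~\ref{lem:first}, we arrive at
\begin{equation}\label{eq:final}
\mathcal E(h)\ \ge\ (n+2)\|h\|^2+(n-2)\|\eta_n\|^2+\sum_{m=2}^nm\,r_m ,
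\end{equation}
which proves \eqref{eq:goal}.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of the equality statement in Theorem~\ref{thm:gap}]
Suppose that $P$ is disconnected. Choose a nonzero $\omega\colon[n]\to\R$ that is constant on components and has sum zero, and let $f(\sigma):=\sum_kk\,\omega(\sigma_k)$. Listing the components in increasing order of $\omega$ shows that $f\ne0$. Comparable elements have equal values of $\omega$, so the word $(\omega(\sigma_1),\ldots,\omega(\sigma_n))$ undergoes the ordinary random-to-random shuffle. In that shuffle, the card in position $k$ moves to the expected position
\[
\frac1n\cdot\frac{n+1}2+\frac{n-1}n\Big(k-\frac{k-1}{n-1}\Big)\frac{n+1}n=\frac{(n+1)(n-2)}{n^2}\,k+\text{constant}.
\]
The constant cancels because $\omega$ has sum zero. So $f$ is an eigenfunction with the required eigenvalue.

For the converse we may assume $n\ge3$, since the only two-element poset that is not a chain is disconnected. Let $h\ne0$ attain equality in \eqref{eq:goal}. Then $\eta_n=0$, every $\Delta_md_m$ vanishes, and every inequality used to derive \eqref{eq:final} is an equality. We show that $\HH$ contains a copy of the reflection representation.

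\vskip.1in
\noindent{\sf Step 1: the spaces $W_m$ with $m<n$.}
The last term of \eqref{eq:Em} vanishes, so $\Pi_mh_j=\beta_m$ for all $j>m$. By Proposition~\ref{prop:filtration}(b), this means that $\tau_k\beta_m=\beta_m$ for $k\ge m+1$.

For $3\le m\le n-1$, the last term of \eqref{eq:hardy} vanishes, so $\gamma_m=\frac{m-2}m\beta_m$. Equality in Lemma~\ref{lem:second} then gives $\|\beta_{m-1}\|^2=\frac{m-2}m\|\beta_m\|^2$. By \eqref{eq:norms}, none of $\beta_2,\ldots,\beta_{n-1}$ is zero. The two vectors \eqref{eq:CS} are therefore nonzero and proportional. Since $\Delta_md_m=0$, this forces $\Delta_m\gamma_m=0$. We conclude that $C_m\beta_m=\frac1{m-1}\beta_m$, and that $S_m\beta_m$ is a nonzero multiple of $\beta_{m-1}$.

\vskip.1in
\noindent{\sf Step 2: the space $W_n$.}
Here $d_n=-\alpha_n$, so $C_n\alpha_n=\frac1{n-1}\alpha_n$. The vector $\eta_{n-1}$ is a linear combination of $\gamma_{n-1}$ and $d_{n-1}$, both of which are killed by $\Delta_{n-1}$. Hence $C_{n-1}^{-1}\eta_{n-1}=(n-2)\eta_{n-1}$. Equality in \eqref{eq:square} for $m=n$ now shows that $\eta_{n-1}$ is a multiple of $S_n\alpha_n$.

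The span of $\alpha_n$ and $S_n\alpha_n$ equals that of $\alpha_n$ and $\tau_{n-1}\alpha_n$, so it is preserved by $\tau_{n-1}$. It contains $\eta_{n-1}+\alpha_n$, and therefore also $\tau_{n-1}(\eta_{n-1}+\alpha_n)=\beta_{n-1}$. Thus $S_n\alpha_n$ is a nonzero multiple of $\beta_{n-1}$.

\vskip.1in
\noindent{\sf Step 3: recovering the components.}
By Steps 1 and 2 and Proposition~\ref{prop:filtration}(a), suitable multiples $u_2,\ldots,u_n$ of $\beta_2,\ldots,\beta_{n-1},\alpha_n$ are unit vectors satisfying \eqref{eq:young}. By Example~\ref{ex:reflection}, there are functions $w_1,\ldots,w_n\in\HH$, not all zero and with sum zero, such that $\tau_k$ exchanges $w_k$ with $w_{k+1}$ and fixes the others.

Given $p\in[n]$ and $\sigma\in\linext{P}$, consider the number $w_k(\sigma)$, where $\sigma_k=p$. It does not change when $\sigma$ is toggled, so it depends only on $p$; call it $\omega(p)$. The function $\omega$ is nonzero and has sum zero. If $q$ covers $p$, then some $\sigma$ has $\sigma_k=p$ and $\sigma_{k+1}=q$. As $\sigma\tau_k=\sigma$, we get $\omega(p)=w_k(\sigma)=w_{k+1}(\sigma)=\omega(q)$. So $\omega$ is constant on components but not constant, and $P$ is disconnected.
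\end{proof}

\begin{ex}
Let $n=3$, so that the bound is $\frac49$. If $1<_P2$ and $1<_P3$, then $\mathbf 1^\perp$ is a line on which $\tau_1=1$ and $\tau_2=-1$. Hence $B=-1$ there, and $\lambda_2(P)=\frac19$. Removing one of the two relations disconnects $P$ and raises $\lambda_2(P)$ to $\frac49$.
\end{ex}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Billiards in a cone and proof of Theorem~\ref{thm:mix}}\label{sec:billiards}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Han's inequality \cite{han} says that, relative to a product measure on $\R^n$, forgetting a random coordinate removes at least a $\frac1n$ fraction of the relative entropy. To forget a coordinate of a point is to remember only an axis-parallel line through it. We show that the same inequality holds in a poset cone, provided that the lines bounce off the walls.

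\subsection{Trajectories}
We allow the walls to be pushed outward by an amount $s\ge0$. Only the case $s=0$ is needed before Section~\ref{sec:algorithms}.

\begin{defn}
Write $|x|:=x_1+\cdots+x_n$, and let
\[
K_s:=\{x\in\R_{\ge0}^n:\ x_p\le x_q+s\text{ whenever $q$ covers $p$}\},\qquad Z(s):=\int_{K_s}e^{-|x|}\,dx .
\]
Let $\mu=\mu_s$ be the probability measure on $K_s$ with density $e^{-|x|}/Z(s)$.
\end{defn}

Under $\mu_0$ all chambers of $\K_P$ are equally likely, and $Z(0)=e(P)/n!$.

\begin{defn}
A \emph{state} is a pair $(x,p)\in K_s\times[n]$, and $p$ is its \emph{active} element. As time runs forward, $x_p$ increases at unit speed while the other coordinates stay fixed. When $x_p$ reaches $x_q+s$ for some $q$ covering $p$, a \emph{collision} occurs and $q$ becomes the active element.

As time runs backward, $x_p$ decreases until one of two things happens. Either $x_o=x_p+s$ for some $o$ covered by $p$, and then $o$ becomes active, or $x_p=0$, and then the motion stops. A \emph{trajectory} $\ell$ is a complete path $(\ell(u))_{u\ge0}$ of states, with time $u=0$ at this stopping point.
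\end{defn}

The successive active elements form a chain in $P$, so a trajectory has fewer than $n$ collisions. We discard the null set of states whose trajectory meets two walls at once. Every remaining state $(x,p)$ lies on a unique trajectory, denoted $\ell_{x,p}$.

\begin{ex}
Take the poset of \eqref{eq:example} and $s=0$. The trajectory through the state $((1,2,3,4),1)$ is $\ell(u)=((u,2,3,4),1)$ for $u<3$, and $\ell(u)=((3,2,u,4),3)$ for $u>3$. It visits the chambers $1234$, $2134$ and $2143$, as in \eqref{eq:example}.
\end{ex}

Given a probability measure $\nu$ on $K_s$ with a density, let $\widehat\nu$ be the distribution of $\ell_{x,p}$ when $x$ is drawn from $\nu$ and $p$ is independent and uniform in $[n]$.

\begin{prop}\label{prop:product}
If $x$ is drawn from $\mu$ and $p$ is independent and uniform, then $(x,p)=\ell(u)$, where $\ell$ has distribution $\widehat\mu$ and $u$ is an independent exponential variable of mean $1$.
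\end{prop}

\begin{proof}
Parametrize a trajectory by its initial state $(z,p_0)$, in which $z_{p_0}=0$. If the active elements up to time $u$ are $p_0,\ldots,p_k$, then the position $x$ at time $u$ is given by
\[
x_{p_i}=z_{p_{i+1}}+s\quad(0\le i<k),\qquad x_{p_k}=u-ks,\qquad x_q=z_q\quad\text{for all other }q.
\]
So on each of finitely many pieces, the bijection $(\ell,u)\mapsto\ell(u)$ permutes coordinates and translates them. It therefore preserves Lebesgue measure. Finally, $e^{-|x|}=e^{-|z|}e^{-u}$.
\end{proof}

\subsection{An entropy inequality for trajectories}

\begin{thm}\label{thm:han}
For any poset $P$ on $[n]$, any $s\ge0$, and any probability measure $\nu$ on $K_s$ with $\Ent{\nu}{\mu}<\infty$,
\[
\Ent{\widehat\nu}{\widehat\mu}\le\left(1-\frac1n\right)\Ent{\nu}{\mu}.
\]
\end{thm}

By Alexandrov's theorem, a convex function $\varphi\colon\R^n\to\R$ has a second order Taylor expansion at almost every point. We write $\nabla\varphi=(\varphi_p)$ and $\nabla^2\varphi=(\varphi_{pq})$ for its coefficients; the latter matrix is positive semidefinite. We will use the following result of Brenier and McCann; see \cite{mccann95}, \cite[Theorem 4.4]{mccann97} and \cite[Chapters 2 and 4]{villani}.

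\begin{thm}[Brenier, McCann]\label{thm:brenier}
Let $f$ and $g$ be probability densities on $\R^n$, with $g$ vanishing outside a compact convex set $Q$. Then there is a convex function $\varphi\colon\R^n\to\R$, all of whose subgradients lie in $Q$, such that
\[
f(x)=g(\nabla\varphi(x))\,\det\nabla^2\varphi(x)\qquad\text{for almost every $x$ with $f(x)>0$.}
\]
\end{thm}

\noindent
Here $\nabla\varphi$ is the monotone map transporting $f$ to $g$. To make $\varphi$ finite everywhere, with all subgradients in $Q$, one replaces it by the supremum of its affine minorants having slope in $Q$.

The next lemma is the reason that billiards interact well with this map.

\begin{lem}\label{lem:monotone}
Let $\varphi\colon\R^n\to\R$ be convex, with all of its subgradients in $K_s$. For almost every state, define
\[
\kappa(x,p):=\varphi_{pp}(x)\,\exp\big(x_p-\varphi_p(x)\big).
\]
Then $\int_0^\infty\kappa(\ell(u))\,e^{-u}\,du\le1$ for almost every trajectory $\ell$.
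\end{lem}

\begin{proof}
By Proposition~\ref{prop:product}, we may assume that $\varphi$ has a second order expansion at the position of $\ell(u)$ for almost every $u$. Let $\varphi_p^-$ and $\varphi_p^+$ denote the left and right partial derivatives, which exist everywhere. When $\ell(u)=(x,p)$, put
\[
Y(u):=u-x_p+\varphi^+_p(x).
\]
We claim that $Y$ is nondecreasing. Between collisions, $u-x_p$ is constant and $\varphi_p^+(x)$ is nondecreasing, by convexity. Consider a collision at $x$ in which $p$ is succeeded by $q$, so that $x_p=x_q+s$. Choose any subgradient $y$ of $\varphi$ at $x$. It lies in $K_s$, so $y_p\le y_q+s$. Therefore
\[
\varphi_p^-(x)-x_p\ \le\ y_p-x_p\ \le\ y_q-x_q\ \le\ \varphi_q^+(x)-x_q ,
\]
and $Y$ does not jump downward. This proves the claim.

Also $Y(0)\ge0$, since the active coordinate is $0$ at time $0$ and subgradients have nonnegative entries. For almost every $u$ we have $Y'(u)=\varphi_{pp}(x)$, and so $\kappa(\ell(u))e^{-u}=Y'(u)e^{-Y(u)}$. This is the derivative of the nondecreasing function $1-e^{-Y(u)}$, which takes values in $[0,1]$. Its integral is therefore at most $1$.
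\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:han}]
Let $\rho:=d\nu/d\mu$ and $\widehat\rho:=d\widehat\nu/d\widehat\mu$. For $R>0$ let $Q:=K_s\cap[0,R]^n$. Apply Theorem~\ref{thm:brenier}, taking for $f$ the density of $\nu$ and for $g$ that of $\mu$ conditioned on $Q$. The determinant of a positive semidefinite matrix is at most the product of its diagonal entries. Hence, for $\mu$-almost every $x$,
\begin{equation}\label{eq:hadamard}
\mu(Q)\,\rho(x)\ \le\ e^{|x|-|\nabla\varphi(x)|}\det\nabla^2\varphi(x)\ \le\ \prod_{p=1}^n\kappa(x,p).
\end{equation}
By the inequality of arithmetic and geometric means,
\[
\Big(\mu(Q)\,\rho(x)\prod_{p=1}^n\widehat\rho(\ell_{x,p})\Big)^{1/n}\le\ \frac1n\sum_{p=1}^n\kappa(x,p)\,\widehat\rho(\ell_{x,p}).
\]
By Proposition~\ref{prop:product} and Lemma~\ref{lem:monotone}, the integral of the right side against $\mu$ is
\[
\int\widehat\rho(\ell)\left(\int_0^\infty\kappa(\ell(u))e^{-u}\,du\right)d\widehat\mu(\ell)\le1 .
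\]
Letting $R\to\infty$ and writing $d\nu=\rho\,d\mu$, we conclude that
\[
\int\rho(x)^{\frac1n-1}\prod_{p=1}^n\widehat\rho(\ell_{x,p})^{1/n}\,d\nu(x)\le1 .
\]
By Jensen's inequality, the logarithm of the integrand has nonpositive mean under $\nu$. That mean is $(\frac1n-1)\Ent{\nu}{\mu}+\Ent{\widehat\nu}{\widehat\mu}$. Both terms are finite, by the \emph{data processing inequality}, which says that applying one Markov kernel to two measures cannot increase their relative entropy.
\end{proof}

\subsection{Returning to the shuffle}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
Take $s=0$. Let $\nu$ have density $e(P)\pi(\sigma)$ with respect to $\mu$ on the chamber $\K_\sigma$. Then $\Ent{\nu}{\mu}=\Ent{\pi}{U}$.

Consider a state $(x,p)$ with $x\in\K_\sigma$ and $p=\sigma_j$. If $j<n$, follow it forward until $x_p$ reaches the next larger coordinate, which belongs to $q=\sigma_{j+1}$. If $p$ and $q$ are incomparable, then $p$ passes $q$ and remains active. Otherwise $q$ covers $p$, the chamber does not change, and $q$ becomes active. In both cases the new chamber is $\sigma\tau_j$, and the active element is in position $j+1$. Continuing in this way, the trajectory $\ell_{x,p}$ ends in the chamber $\sigma\partial_j$.

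Thus $\sigma\partial_j$ is a function of the trajectory. Let $\pi'$ be its distribution when $\sigma$ is drawn from $\pi$ and $j$ is uniform. The final chamber has distribution $\pi'$ under $\widehat\nu$, and distribution $U$ under $\widehat\mu$. Moreover, $\pi M_P$ is obtained from $\pi'$ by applying a random $\partial_i^{-1}$, an operation that preserves $U$. Data processing and Theorem~\ref{thm:han} give
\[
\Ent{\pi M_P}{U}\le\Ent{\pi'}{U}\le\Ent{\widehat\nu}{\widehat\mu}\le\left(1-\tfrac1n\right)\Ent{\pi}{U}.
\]
Every $\pi$ has $\Ent{\pi}{U}\le\log e(P)\le n\log n$. By Pinsker's inequality, the total variation distance after $t$ steps is at most $(\frac12e^{-t/n}n\log n)^{1/2}$, which proves the second assertion.
\end{proof}

\subsection{An aside on other reflection groups}

Let $W$ be a finite reflection group acting irreducibly on $\R^n$. Let $\K$ be a \emph{cone} of its arrangement, that is, a nonempty intersection of open halfspaces bounded by reflecting hyperplanes. Let $\mathcal O$ be the $W$-orbit of a unit vector. A state is now a pair $(x,v)\in\K\times\mathcal O$. The point $x$ moves with velocity $v$, and $v$ is reflected whenever $x$ hits a wall of $\K$. Because the walls contain the origin, the quantity $u:=\ip xv$ is unchanged at collisions. It increases at unit speed, and we use it as the time.

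Define a Markov chain $M$ on the chambers inside $\K$ as follows. Choose a standard Gaussian point $x$ conditioned to lie in the current chamber, and a uniform $v\in\mathcal O$. Move along the trajectory of $(x,v)$ to an independent standard Gaussian time, and record the chamber reached.

\begin{thm}\label{thm:coxeter}
Let $U$ be the uniform distribution on the chambers inside $\K$. Then $\Ent{\pi M}{U}\le(1-\frac1n)\Ent{\pi}{U}$ for every distribution $\pi$ on these chambers.
\end{thm}

\begin{proof}
Let $\mu$ be the standard Gaussian measure conditioned on $\K$. It gives all chambers the same mass. We check that Proposition~\ref{prop:product}, Lemma~\ref{lem:monotone} and \eqref{eq:hadamard} have analogues. The proof of Theorem~\ref{thm:han} then applies, with means over $\mathcal O$ in place of means over $[n]$ and with $Q$ the intersection of $\overline\K$ with a large ball. The assertion follows by data processing.

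A trajectory has the form $u\mapsto(w_u(z+uv_0),\,w_uv_0)$. Here $(z,v_0)$ is its state just after time $0$, so that $z\perp v_0$, and $w_u\in W$ changes only when the straight line $z+uv_0$ crosses a reflecting hyperplane. So $(\ell,u)\mapsto\ell(u)$ is a piecewise isometry, and $\|x\|^2=\|z\|^2+u^2$. Under $\mu$, the time $u$ is therefore a standard Gaussian variable independent of $\ell$.

Next, let $\varphi$ be convex with subgradients in $\overline\K$, and put
\[
\kappa(x,v):=\ip{v}{\nabla^2\varphi(x)\,v}\,\exp\left(\tfrac12\ip xv^2-\tfrac12\ip{\nabla\varphi(x)}{v}^2\right).
\]
Let $Y(u)$ be the right derivative of $\varphi$ along the trajectory. At a collision, the change $v'-v$ in velocity is a positive multiple of the inward normal of the wall. Hence $\ip y{v'}\ge\ip yv$ for every $y\in\overline\K$, and $Y$ is nondecreasing as before. Consequently
\[
\int_\R\kappa(\ell(u))\,e^{-u^2/2}\,du=\int_\R Y'(u)\,e^{-Y(u)^2/2}\,du\le\sqrt{2\pi}.
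\]

Finally, by irreducibility the average of $vv^{\mathsf T}$ over $\mathcal O$ is $\frac1nI$. So $\|y\|^2=n\,\E_v\ip yv^2$ for every $y$. For positive definite $A$, concavity of the logarithm gives
\[
\log\det A=n\,\E_v\ip v{(\log A)v}\le n\,\E_v\log\ip v{Av}.
\]
It follows that $(\mu(Q)\rho(x))^{1/n}$ is at most the geometric mean of the numbers $\kappa(x,v)$, which is the analogue of \eqref{eq:hadamard}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Sampling, counting, and proofs of Corollary~\ref{cor:sample} and Theorem~\ref{thm:count}}\label{sec:algorithms}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Random chambers}

\begin{proof}[Proof of Corollary~\ref{cor:sample}]
For (a), find one linear extension by topological sorting, in time $O(n^2)$. Each step of the shuffle performs fewer than $n$ toggles, and each toggle takes one comparison. Now apply Theorem~\ref{thm:mix}.

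For (b), suppose that an algorithm never makes more than $N$ comparisons. Run it on the antichain, and independently choose a uniform ordered pair $(a,b)$ of distinct elements. With probability at least $\frac12-N/\binom n2$, the algorithm never compares $a$ with $b$ and outputs $b$ before $a$. The same is then true for some fixed pair $(a,b)$. Those runs are unchanged on the poset whose only relation is $a<_Pb$, where their output is not a linear extension. Hence $\frac12-N/\binom n2\le\frac14$.

For (c), equation \eqref{eq:DKR} says that the ratios form the distribution function of $n-\LRmax_P(\sigma)$ for uniform $\sigma$. This statistic can be computed in time $O(n^2)$ from its definition in \cite[Section 3.2]{DKR}. Generate $O(\eps^{-2})$ independent linear extensions by (a), each within distance $\eps/2$ of uniform, and output the empirical distribution function. The Dvoretzky--Kiefer--Wolfowitz inequality bounds the remaining error by $\eps/2$, with probability at least $\frac34$.
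\end{proof}

\subsection{The number of chambers}

We interpolate between the cone and the whole orthant by varying $s$. Relaxing the order constraints in this way was used by Talvitie, Kangas, Niinim\"aki and Koivisto \cite{TKNK}, and our choice of schedule follows Lov\'asz and Vempala \cite{LV}. We first list the upper and lower covers of every element, which takes $O(n^3)$ operations. We also relabel $P$ so that $p<_Pq$ implies $p<q$.

\begin{lem}\label{lem:samplemu}
For any $s\ge0$ and $0<\delta<1$, a point within total variation distance $\delta$ of $\mu_s$ can be generated with $O(n^2\log(n/\delta))$ operations.
\end{lem}

\begin{proof}
Start from $n$ independent exponential variables, sorted increasingly. This point lies in $K_s$, and its relative entropy with respect to $\mu_s$ is $\log(n!\,Z(s))\le n\log n$. In one step, choose $p$ uniformly, trace the state $(x,p)$ back to the start of its trajectory, and run forward for an independent exponential time.

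By Proposition~\ref{prop:product}, the forward run takes $\widehat\mu$ to $\mu$. So by Theorem~\ref{thm:han} and data processing, each step multiplies the relative entropy by at most $1-\frac1n$. Thus $O(n\log(n/\delta))$ steps suffice.

To trace a trajectory in one direction, we inspect the upper covers, or the lower covers, of each active element. The active elements form a chain. Any element of $P$ covers at most one member of a chain, and is covered by at most one. Hence a step takes $O(n)$ operations.
\end{proof}

\begin{lem}\label{lem:Z}
Let $s>0$ and $a:=1+n^{-1/2}$.
\begin{itemize}
\item[(a)] We have $1-ne^{-s}\le Z(s)\le1$ and $Z(0)\le Z(s)\le e^{n^2s}Z(0)$.
\item[(b)] If $x$ is drawn from $\mu_s$, then $X:=a^ne^{-(a-1)|x|}$ satisfies $\E X=Z(as)/Z(s)$ and $\E X^2\le3\,(\E X)^2$.
\end{itemize}
\end{lem}

\begin{proof}
The first pair of inequalities in (a) holds because $[0,s]^n\subseteq K_s\subseteq\R^n_{\ge0}$. The second holds because $K_0\subseteq K_s$, while translation by $(s,2s,\ldots,ns)$ carries $K_s$ into $K_0$.

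For (b), note that $K_{bs}=bK_s$ for $b>0$. A change of variables gives $\E\,e^{-(b-1)|x|}=b^{-n}Z(bs)/Z(s)$. Taking $b=a$ yields the mean of $X$, and taking $b=2a-1$ yields
\[
\frac{\E X^2}{(\E X)^2}=\left(\frac{a^2}{2a-1}\right)^n\frac{Z((2a-1)s)\,Z(s)}{Z(as)^2}.
\]
The first factor is at most $(1+\frac1n)^n\le3$. The set $\{(x,s):s\ge0,\ x\in K_s\}$ is convex, so $Z$ is a marginal of a log-concave function. It is therefore log-concave by Pr\'ekopa's theorem \cite{prekopa}, and the second factor is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Let $s_i:=a^i\eps/(8n^2)$, and let $L$ be the least index with $s_L\ge\log(8n/\eps)$. Then $L=O(\sqrt n\log(n/\eps))$. By Lemma~\ref{lem:Z}(a),
\begin{equation}\label{eq:ends}
e(P)\ \le\ n!\,\frac{Z(s_0)}{Z(s_L)}\ \le\ \frac{\exp(\eps/8)}{1-\eps/8}\;e(P).
\end{equation}
Put $N:=\lceil200L/\eps^2\rceil$. For each $0\le i<L$, average $N$ independent copies of the variable $X$ of Lemma~\ref{lem:Z}(b) with $s=s_i$. Let $A$ be the product of these $L$ independent averages, and output $n!/A$.

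With exact samples we would have $\E A=Z(s_L)/Z(s_0)$ and
\[
\frac{\operatorname{Var}A}{(\E A)^2}\le\left(1+\frac2N\right)^L-1\le\frac{\eps^2}{99}.
\]
By Chebyshev's inequality, $|A/\E A-1|\le\eps/2$ except with probability $\frac4{99}$. In that event, \eqref{eq:ends} shows that $n!/A$ is within a factor $\exp(\pm\eps)$ of $e(P)$.

We draw the $LN$ samples by Lemma~\ref{lem:samplemu} with $\delta=1/(10LN)$, which raises the probability of failure by at most $\frac1{10}$. There are $O(n\eps^{-2}\log^2(n/\eps))$ samples, and each costs $O(n^2\log(n/\eps))$ operations.
\end{proof}

\begin{rem}
Suppose that $P$ is given by its Hasse diagram, with maximum degree $d\ge1$, and that every chain has at most $b$ elements. Then a step in Lemma~\ref{lem:samplemu} costs only $O(bd)$ operations. Taking $s=0$ and sorting the coordinates gives an almost uniform linear extension in $O(bd\,n\log(n/\eps))$ operations.
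\end{rem}

Theorem~\ref{thm:gap} says that no poset has a larger second eigenvalue than the antichain. Comparing Theorem~\ref{thm:mix} with \eqref{eq:free-mix} suggests asking the same about the mixing time.

\begin{question}
Does the shuffle mix within $(\frac34+o(1))\,n\log n$ steps for every poset on $[n]$?
\end{question}

Corollary~\ref{cor:sample}(c) and Theorem~\ref{thm:count} approximate, in polynomial time and with small relative error, each Whitney number that is at least an inverse polynomial fraction of $e(P)$. They give no such approximation of the smaller ones.

\begin{prob}
For which fixed $t>0$, other than $t=1$, can the polynomial \eqref{eq:DKR} be approximated with small relative error in randomized polynomial time?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AST} A. Ayyer, A. Schilling and N. M. Thi\'ery, Spectral gap for random-to-random shuffling on linear extensions, \emph{Exp. Math.} 26 (2017).

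\bibitem{BGHP} J. Banks, S. M. Garrabrant, M. L. Huber and A. Perizzolo, Using TPA to count linear extensions, \emph{J. Discrete Algorithms} 51 (2018).

\bibitem{BDHKL} G. Barkley, C. Defant, E. Hodges, N. Kravitz and M. Lee, Bender--Knuth billiards in Coxeter groups, \emph{Forum Math. Sigma} 13 (2025).

\bibitem{barthe} F. Barthe, On a reverse form of the Brascamp--Lieb inequality, \emph{Invent. Math.} 134 (1998).

\bibitem{BKW} E. P. Bernard, W. Krauth and D. B. Wilson, Event-chain Monte Carlo algorithms for hard-sphere systems, \emph{Phys. Rev. E} 80 (2009).

\bibitem{BN} M. Bernstein and E. Nestoridi, Cutoff for random to random card shuffle, \emph{Ann. Probab.} 47 (2019).

\bibitem{BW} G. Brightwell and P. Winkler, Counting linear extensions, \emph{Order} 8 (1991).

\bibitem{brown} K. S. Brown, Semigroups, rings, and Markov chains, \emph{J. Theoret. Probab.} 13 (2000).

\bibitem{BD} R. Bubley and M. Dyer, Faster random generation of linear extensions, \emph{Discrete Math.} 201 (1999).

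\bibitem{DS} A. B. Dieker and F. V. Saliola, Spectral analysis of random-to-random Markov chains, \emph{Adv. Math.} 323 (2018).

\bibitem{DKR} G. Dorpalen-Barry, J. S. Kim and V. Reiner, Whitney numbers for poset cones, arXiv:1906.00036.

\bibitem{DFK} M. Dyer, A. Frieze and R. Kannan, A random polynomial-time algorithm for approximating the volume of convex bodies, \emph{J. ACM} 38 (1991).

\bibitem{han} T. S. Han, Nonnegative entropy measures of multivariate symmetric correlations, \emph{Inform. and Control} 36 (1978).

\bibitem{huber} M. Huber, Fast perfect sampling from linear extensions, \emph{Discrete Math.} 306 (2006).

\bibitem{JLLV} H. Jia, A. Laddha, Y. T. Lee and S. Vempala, Reducing isotropy and volume to KLS, \emph{Proc. 53rd ACM Symposium on Theory of Computing} (2021).

\bibitem{KK} A. Karzanov and L. Khachiyan, On the conductance of order Markov chains, \emph{Order} 8 (1991).

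\bibitem{kassabov} M. Kassabov, Subspace arrangements and property T, \emph{Groups Geom. Dyn.} 5 (2011).

\bibitem{LLO} J. Leake, K. Lindberg and S. Oveis Gharan, Optimal trickle-down theorems for path complexes via $\mathcal C$-Lorentzian polynomials with applications to sampling and log-concave sequences, arXiv:2503.01005.

\bibitem{LV} L. Lov\'asz and S. Vempala, Simulated annealing in convex bodies and an $O^*(n^4)$ volume algorithm, \emph{J. Comput. System Sci.} 72 (2006).

\bibitem{mccann95} R. J. McCann, Existence and uniqueness of monotone measure-preserving maps, \emph{Duke Math. J.} 80 (1995).

\bibitem{mccann97} R. J. McCann, A convexity principle for interacting gases, \emph{Adv. Math.} 128 (1997).

\bibitem{oppenheim} I. Oppenheim, Local spectral expansion approach to high dimensional expanders, Part I: Descent of spectral gaps, \emph{Discrete Comput. Geom.} 59 (2018).

\bibitem{prekopa} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973).

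\bibitem{RSW} V. Reiner, F. Saliola and V. Welker, Spectra of symmetrized shuffling operators, \emph{Mem. Amer. Math. Soc.} 228 (2014).

\bibitem{stanley} R. P. Stanley, Promotion and evacuation, \emph{Electron. J. Combin.} 16(2) (2009).

\bibitem{subag} E. Subag, A lower bound for the mixing time of the random-to-random insertions shuffle, \emph{Electron. J. Probab.} 18 (2013).

\bibitem{TKNK} T. Talvitie, K. Kangas, T. Niinim\"aki and M. Koivisto, A scalable scheme for counting linear extensions, \emph{Proc. 27th International Joint Conference on Artificial Intelligence} (2018).

\bibitem{villani} C. Villani, \emph{Topics in Optimal Transportation}, Graduate Studies in Mathematics 58, Amer. Math. Soc., 2003.

\bibitem{wilson} D. B. Wilson, Mixing times of lozenge tiling and card shuffling Markov chains, \emph{Ann. Appl. Probab.} 14 (2004).

\bibitem{zaslavsky} T. Zaslavsky, A combinatorial analysis of topological dissections, \emph{Adv. Math.} 25 (1977).

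\end{thebibliography}

\end{document}
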